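\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs,fullpage}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\V}{\mathsf{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\de}{\partial}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Aut}{Aut}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Theta classes of singularities and the negative ADE Witten conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach a Theta class to every isolated hypersurface singularity equipped with a meromorphic volume form that has neither zeros nor simple poles. It is the limit of an explicit semisimple cohomological field theory, and the condition on the form is necessary and sufficient for the limit to exist along every Morsification. For weighted homogeneous data we obtain tautological relations in the Chow ring of $\Mbar_{g,n}$. The negative $r$-spin class and relations are the case $(z^r,dz/z^2)$. For simple singularities we prove that the descendant potential is a tau function of the Drinfeld--Sokolov hierarchy, which extends the negative $r$-spin Witten conjecture to types $D$ and $E$. We also determine, for each Dynkin type, exactly which degrees such a theory can have.
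\end{abstract}

\maketitle

\section{Introduction and results}

Witten's $r$-spin conjecture \cite{Wit93,FSZ10} is the type $A$ case of a theorem about simple singularities: each of them carries a cohomological field theory (CohFT) whose descendant potential is a tau function of the corresponding Drinfeld--Sokolov hierarchy \cite{GM05,FGM10,FJR13}.

In type $A$ there is also a theory of negative spin. Generalising work of Norbury \cite{Nor23}, Chidambaram, Garcia-Failde and Giacchetto \cite{CGG25} built a CohFT $\Theta^r$ from $r$-th roots of the anticanonical bundle. They identified it with one homogeneous component of an explicit sum over stable graphs, and showed that the higher components are tautological relations. They also derived $\mathcal W$-constraints, and proved that the potential is an $r$-KdV tau function for $r=2,3$.

Integrability has since been proved for all $r$ \cite{ABDKS25,GJZ23}, and for the classes $\Theta^{r,s}$, $1\le s\le r-1$, which include $\Theta^r=\Theta^{r,r-1}$ \cite{BCGS25}. Genlik and Janda \cite{GJ26} deduced the relations of \cite{CGG25} from Pixton's, and so lifted them to the Chow ring. All these results concern type $A$, and the relations concern only $s=r-1$. It was suggested in \cite{CGG25} that singularity theory might explain the graph sum. We give such an explanation, and use it to extend the classes and the relations to arbitrary singularities, and integrability to all simple ones.

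\subsection*{Theta classes of singularities}
We work in the tautological Chow ring of $\Mbar_{g,n}$ with complex coefficients, and assume $n\geq1$ unless stated otherwise. The map forgetting the last point is denoted by $\pi$.

Let $f$ have an isolated critical point at $0\in\C^N$, and let $\omega\ne0$ be a germ of meromorphic $N$-form. A \emph{Morsification} is a deformation $F(x,\tau)$ of $f$ over a smooth base, whose general member has only non-degenerate critical points, none of them on the divisor of $\omega$. For general $\tau$, the expansions of the integrals $\int e^{-F/u}\omega$ and $\int e^{-F/u}\phi_a$ define a semisimple CohFT $\Omega$ by the graph sum \eqref{eq:graph}. Here $(\phi_a)$ is a \emph{frame}, that is, a suitably normalised lift of a basis of the Milnor ring to holomorphic forms. The individual terms of the sum are singular at $\tau=0$.

\begin{introthm}[Existence]\label{A}
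The following are equivalent.
\begin{enumerate}
\item For every Morsification, all the classes $\Omega_{g,n}$ extend holomorphically to $\tau=0$.
\item For every Morsification, $\Omega_{0,3}$ and $\Omega_{1,1}$ extend holomorphically to $\tau=0$.
\item The form $\omega$ has neither zeros nor simple poles. That is, $\omega=dx/H$ and every irreducible factor of the holomorphic germ $H$ occurs at least twice.
\end{enumerate}
In this case the value $\Theta^{f,\omega}$ at $\tau=0$ is a CohFT on the Milnor ring of $f$. It depends only on $f$, $\omega$ and the frame at $\tau=0$.
\end{introthm}

For $H=1$ this is the Saito--Givental theory of $f$. Its analyticity was proved by Milanov \cite{Mil14} for intersection numbers, and Janda \cite{Jan18} studied the analogous problem for classes. We follow them in reducing to degenerations of codimension one. The new degeneration is a critical point crossing a pole of $\omega$.

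\subsection*{Tautological relations}
Suppose that the variables have weights in $(0,1)$, that $f$ is homogeneous of weight $1$, and that $\omega$ and the frame are homogeneous. The weight of a form includes that of $dx$. Write $\boldsymbol\phi=(\phi_{a_1},\dots,\phi_{a_n})$ and
\begin{equation}\label{eq:D}
D=N(g-1)+\sum_{i=1}^n\wt\phi_{a_i}-(2g-2+n)\wt\omega .
\end{equation}

\begin{introthm}[Tautological relations]\label{B}
Let $\omega$ have neither zeros nor simple poles, and let $F=f-\sum_i\tau_ix_i$. Then
\[
[\Omega_{g,n}(\boldsymbol\phi)]_d=0\quad\text{for } d>D,\qquad\qquad
[\Omega_{g,n}(\boldsymbol\phi)]_D=\Theta^{f,\omega}_{g,n}(\boldsymbol\phi).
\]
If $\xi$ is a holomorphic vector field such that $\mathcal L_\xi\omega=\omega$ and $\nu=(\xi f)\omega$ is holomorphic, then $\nu$ is a modified unit:
\[
\Theta^{f,\omega}_{g,n+1}(\boldsymbol\phi,\nu)=\psi_{n+1}\,\pi^*\Theta^{f,\omega}_{g,n}(\boldsymbol\phi).
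\]
\end{introthm}

The basic examples come from spin curves. Fix $1\le s\le r-1$ and put $k=s-r$. Let $\mathcal K$ be the dualising sheaf of a curve $C$. On the moduli space of roots $L^{r}\cong\mathcal K_{\log}^{k}(-\sum a_iq_i)$, where the $q_i$ are the markings, the spaces $H^1(C,L)$ form a vector bundle $\mathcal V$. Let $\rho$ be the map to $\Mbar_{g,n}$. If $r=2m$ and $k,a_i$ are odd, then $L^m\otimes\mathcal K^{(1-k)/2}(\sum\frac{a_i-k}2q_i)$ is a theta characteristic when $C$ is smooth. Its parity defines a locally constant sign $\operatorname{sgn}$ on the moduli space.

\begin{introthm}[Spin curves]\label{C}\leavevmode
\begin{enumerate}
\item For $F=z^r/r-\epsilon z$, $\omega=d(z^k)$ and $\phi_a=z^{a-1}dz$ with $1\le a\le r-1$, the Theta class is
\[
\Theta^{r,s}_{g,n}=r^{D+1-g}\,k^{2-2g-n}\,\rho_*c_D(\mathcal V).
\]
The relations of Theorem~\ref{B} also hold for $n=0$, unless $s=r-1$ and $d=3g-3$. In that case
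\[
\int_{\Mbar_g}\Omega_{g,0}=-\chi(\mathcal M_g)\,\epsilon^{2-2g}\qquad\text{for every } r.
\]
\item Let $r=2m\ge6$ and let $s$ be odd. For the $D_{m+1}$ family $F=x^m/r+xy^2/2-\tau y$ and $\omega=\frac k2x^{(k-1)/2}dx\,dy$, the graph sum is holomorphic at $\tau=0$. On the forms $\phi_a=\frac12x^{(a-1)/2}dx\,dy$, $a=1,3,\dots,r-1$, its value there is
\[
2^{g-1}r^{D+1-g}\,k^{2-2g-n}\,\rho_*\bigl(\operatorname{sgn}\cdot c_D(\mathcal V)\bigr).
\]
It vanishes if one argument is $\phi_*=\frac12y\,dx\,dy$, and $\phi_s$ is a modified unit.
\item For singularities in disjoint variables, $\Theta^{f_1+f_2,\,\omega_1\wedge\omega_2}=\Theta^{f_1,\omega_1}\cdot\Theta^{f_2,\omega_2}$.
\end{enumerate}
\end{introthm}

For $s=r-1$, the graph sum in (1) is that of \cite{CGG25}, where the exceptional term was computed for $r=2$.

\subsection*{Integrability}
Now let $f$ be a simple singularity of type $\mathfrak g$, with Coxeter number $h$. The members $\phi_a$ of a homogeneous frame correspond to the exponents $m_a$ of $\mathfrak g$.

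\begin{introthm}[Negative ADE Witten conjecture]\label{D}
If $\omega$ has neither zeros nor simple poles, then the descendant potential of $\Theta^{f,\omega}$ is a tau function of the Drinfeld--Sokolov hierarchy of type $\mathfrak g$. The same holds for any $\omega$ and any deformation of $f$ for which the graph sum is holomorphic at $\tau=0$.
\end{introthm}

Thus the signed Euler classes of Theorem~\ref{C}(2) solve the $D_{m+1}$ hierarchy. In cohomology and up to normalisation, $\Theta^{x^p,dx}$ is Witten's $p$-spin class $W^p$ \cite{PPZ19}. So, for example, $W^3\cdot\Theta^4$ solves the $E_6$ hierarchy and $W^3\cdot\Theta^5$ solves the $E_8$ hierarchy.

For $\omega=dx/H$ and $s=h+1-h\wt H$, the degree \eqref{eq:D} equals
\begin{equation}\label{eq:Ds}
3g-3+n+\frac1h\Bigl(\sum_{i=1}^n m_{a_i}-s(2g-2+n)\Bigr).
\end{equation}
The positive theory has $s=h+1$, and $\Theta^r$ has $s=h-1$. Our construction reaches every value of $s$ that can occur.

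\begin{introthm}[The exact range]\label{E}
Let $s$ be an integer. There is a CohFT on the Milnor ring of type $\mathfrak g$, of pure degree \eqref{eq:Ds} and with a modified unit, whose descendant potential is a non-constant tau function of type $\mathfrak g$, if and only if $s$ appears in the following table.
\begin{center}
\begin{tabular}{llll}
\toprule
$\mathfrak g$ & $s$ & $f$ & $H$, in the same order as $s$\\
\midrule
$A_{r-1}$ & $1,2,\dots,r-1$ & $z^r$ & $z^{r+1-s}$\\
$D_{m+1}$, $m\ge3$ & $1,3,\dots,2m-1$ & $x^m+xy^2$ & $x^{(2m+1-s)/2}$\\
$E_6$ & $1,4,5,7$ & $x^3+y^4$ & $y^4,\ y^3,\ x^2,\ y^2$\\
$E_7$ & $1,5,7,11,13$ & $x^3+xy^3+z^2$ & $z^2,\ xy^2,\ x^2,\ y^2,\ x$\\
$E_8$ & $1,7,11,13,19$ & $x^3+y^5$ & $y^5,\ y^4,\ x^2,\ y^3,\ y^2$\\
\bottomrule
\end{tabular}
\end{center}
\end{introthm}

In particular, the literal analogue $s=h-1$ of the negative $r$-spin theory exists in types $A$ and $D$, and does not exist in type $E$. The entries with a simple pole require specially chosen deformations. For $s=1$, solutions of Br\'ezin--Gross--Witten type were studied from the side of integrable systems in \cite{LWZ19}. In type $E_7$ our classes are defined by the graph sum only, and we give no construction from spin curves. We do not study $\mathcal W$-constraints.

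\subsection*{Outline of the paper}
Section~\ref{s:graph} defines the graph sum. Section~\ref{s:reg} proves Theorems~\ref{A} and~\ref{B}, Section~\ref{s:spin} proves Theorem~\ref{C}, and Section~\ref{s:int} proves Theorems~\ref{D} and~\ref{E}.

\section{Graph sums from oscillating integrals}\label{s:graph}

\subsection{Frames}
A \emph{family} is a holomorphic function $F(x,\tau)$, with $x$ in an open subset of $\C^N$ and $\tau$ in a complex manifold $B$, such that the fibrewise critical locus is finite over $B$, of degree $\ell$, and the general $F_\tau$ is Morse. All statements are local on $B$, and only $dF$ matters for the definitions.

A \emph{form} is an expression $\alpha=G\,dx$, where $G$ is a power series in $u$ whose coefficients are meromorphic in $(x,\tau)$. A series is called holomorphic if its coefficients are, and a \emph{unit} if in addition its constant term has no zeros. For a fixed $(g,n)$ only finitely many coefficients play a role.

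At a non-degenerate critical point $p$ where $\alpha$ has no pole, formal Gaussian integration defines
\[
\br{\alpha}_p(u)=(2\pi u)^{-N/2}\int e^{-(F-F(p))/u}\alpha=\frac{G(p)}{\sqrt{\det F''(p)}}+O(u)\ \in\C[[u]].
\]
The choice of square root cancels in the pairing and in the graph sum below. We write $\alpha\equiv\alpha'$ if all brackets agree. Then $u\,d\beta\equiv dF\wedge\beta$. In particular, for a vector field $\xi$,
\begin{equation}\label{eq:parts}
u\,\mathcal L_\xi\alpha\equiv(\xi F)\,\alpha .
\end{equation}

Set $(\alpha,\alpha')=\sum_p\br\alpha_p(u)\br{\alpha'}_p(-u)$. On holomorphic forms this is the higher residue pairing \cite{Sai83,Pha85}: it extends holomorphically to all of $B$, and its constant term is the Grothendieck residue pairing, which is non-degenerate on the Jacobian ring of every $F_\tau$.

\begin{definition}
A \emph{frame} consists of holomorphic forms $\phi_1,\dots,\phi_\ell$ such that the matrix $\eta_{ab}=(\phi_a,\phi_b)$ is independent of $u$ and invertible on $B$.
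\end{definition}

Frames exist. Lift a basis of the Jacobian ring, and let $P=\eta+O(u)$ be its Gram matrix. Since $P(-u)^t=P(u)$, applying the matrix $(P\eta^{-1})^{-1/2}$ gives a frame. This procedure preserves homogeneity, and changes nothing at parameters where $P=\eta$. Every holomorphic form has the holomorphic expansion $\alpha\equiv\sum\eta^{ab}(\alpha,\phi_a)\phi_b$.

\subsection{The graph sum}
The frame condition gives $\sum\eta^{ab}\br{\phi_a}_p(u)\br{\phi_b}_q(-u)=\delta_{pq}$. Hence
\[
E_{pq}(u,u')=\frac{\delta_{pq}-\sum_{a,b}\eta^{ab}\br{\phi_a}_p(u)\br{\phi_b}_q(u')}{u+u'}
\]
is a power series. For a series $c=c_0\exp(\sum_{j\geq1}c_ju^j)$, let $\V(c)=c_0^{2-2g-n}\exp(-\sum_jc_j\kappa_j)$ on $\Mbar_{g,n}$. For a form $\omega$ and general $\tau$ we define
\begin{equation}\label{eq:graph}
\Omega_{g,n}(\alpha_1,\dots,\alpha_n)=\sum_{\Gamma}\sum_{p}\frac{1}{|\Aut\Gamma|}\,\iota_{\Gamma*}\Bigl[\prod_v\V\bigl(\br\omega_{p(v)}\bigr)\prod_{i=1}^n\br{\alpha_i}_{p(i)}(\psi_i)\prod_{\{e,e'\}}E_{p(e)p(e')}(\psi_e,\psi_{e'})\Bigr].
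\end{equation}
Here $\Gamma$ runs over stable graphs, with gluing map $\iota_\Gamma$, vertices $v$ and edges $\{e,e'\}$. The map $p$ colours the vertices by critical points, and legs and half-edges inherit the colour of their vertex. A critical point that lies on the polar divisor of $\omega$ for all $\tau$ is \emph{omitted}: it is not used as a colour. Omitted points will be needed only for two theories of type $E_7$.

\begin{lemma}\label{l:formal}
Write $\boldsymbol\alpha=(\alpha_1,\dots,\alpha_n)$.
\begin{enumerate}
\item On the span of the frame, $\Omega$ is a CohFT with pairing $\eta$. If no point is omitted, then $\Omega_{g,n+1}(\boldsymbol\phi,\omega)=\pi^*\Omega_{g,n}(\boldsymbol\phi)$.
\item We always have $\Omega_{g,n+1}(\boldsymbol\alpha,u\omega)=\psi_{n+1}\pi^*\Omega_{g,n}(\boldsymbol\alpha)$.
\item As a formal series in $\delta$, the graph sum for $\omega+\delta$ is $\sum_j\frac{1}{j!}\pi_{j*}\Omega_{g,n+j}(\boldsymbol\alpha,-u\delta,\dots,-u\delta)$, where $\pi_j$ forgets $j$ points.
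\item Multiplying $\omega$ by a scalar series $c(u)$ multiplies $\Omega$ by $\V(c)$.
\item For families in disjoint variables, the graph sum of $(F_1+F_2,\omega_1\wedge\omega_2)$ in the product frame is the product of the two graph sums.
\end{enumerate}
\end{lemma}

\begin{proof}
Formula \eqref{eq:graph} is the action of an $R$-matrix, with $R^{-1}$ given by $\br{\phi_a}_p$, on the direct sum of the rank one theories $\V(\br\omega_p)$. The summand is zero if $p$ is omitted. So (1) is standard, see \cite[section 2]{PPZ15} and \cite[section 3.2]{CGG25}.

For a single vertex, (2) follows from $\kappa_j=\pi^*\kappa_j+\psi_{n+1}^j$, and (3) is the usual expression of push-forwards of $\psi$-monomials by $\kappa$-classes. In both statements each new leg carries a factor $\psi$. So the graphs that are unstable without the new legs contribute zero, and the other $\psi$-classes may be replaced by their pull-backs. This reduces (2) and (3) to a single vertex. Statement (4) is the additivity of $\kappa$-classes over the vertices.

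For (5) we use the intersection formula for strata \cite[appendix A]{GP03}. An edge of the product comes from the first factor, from the second, or from both, and in the last case it has the excess class $-(\psi+\psi')$. Its total weight is $E^1\otimes1+1\otimes E^2-(\psi+\psi')E^1\otimes E^2$, which is the edge series of the product frame.
\end{proof}

\subsection{Locality}
\begin{definition}
The pair $(F,\omega)$ is \emph{regular} at $\tau_0$ if $\Omega_{g,n}(\boldsymbol\alpha)$ extends holomorphically to $\tau_0$ whenever $n\ge1$ and the $\alpha_i$ are holomorphic. It is \emph{strongly regular} if moreover $\Omega_{g,n+1}(\boldsymbol\alpha,\varphi\omega)$ extends for all such $\boldsymbol\alpha$ and all holomorphic series $\varphi(x,\tau,u)$.
\end{definition}

Each critical point of $F_{\tau_0}$ gives a germ of a family. Choose a frame for each germ. Let $(e_b)$ be the union of these frames, each form being taken as zero near the other points, and let $\eta_{\rm loc}$ be its pairing. The graph sum $\Omega^{\rm loc}$ formed with $(e_b)$ is the direct sum of the graph sums of the germs. Write $\phi_a\equiv\sum_bM_a^b(u)e_b$.

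\begin{lemma}\label{l:local}
The class $\Omega_{g,n}(\boldsymbol\alpha)$ is the sum over stable graphs with $\Omega^{\rm loc}$ at the vertices, $\alpha_i$ at the legs, and $\sum Q^{bc}(\psi,\psi')\,e_b\otimes e_c$ at the edges, where
\begin{equation}\label{eq:Q}
Q^{bc}(u,u')=\frac{\eta_{\rm loc}^{bc}-\sum_{a,a'}\eta^{aa'}M_a^b(u)M_{a'}^c(u')}{u+u'}.
\end{equation}
Consequently, regularity and strong regularity are independent of the frame, and each holds at $\tau_0$ if it holds for all the germs. The value at $\tau_0$ depends on the frame only through its restriction to $\tau_0$.
\end{lemma}

\begin{proof}
We have $E_{pq}=E^{\rm loc}_{pq}+\sum Q^{bc}\br{e_b}_p\br{e_c}_q$. Expand every edge accordingly and contract the edges carrying $E^{\rm loc}$. This gives the formula. The series $M$ and $Q$ are holomorphic, and every vertex has a holomorphic leg or a half-edge, so both kinds of regularity pass from $\Omega^{\rm loc}$ to $\Omega$. The same formula compares any two frames. If they agree at $\tau_0$, then $M=1$ and $Q=0$ there.
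\end{proof}

A Morse germ has a frame $e$ with $\br e_p=1$, and its graph sum is just $\V(\br\omega_p)$. It is strongly regular if $\omega/dx$ is a unit.

\section{Regularity and tautological relations}\label{s:reg}

We use repeatedly Hartogs' theorem, by which holomorphic functions on a manifold extend across analytic subsets of codimension two. It applies to our classes because the tautological ring is finite-dimensional.

\subsection{Two critical points collide}
\begin{lemma}\label{l:A2}
At a critical point of type $A_2$ where $\omega/dx$ is a unit, the graph sum is holomorphic for all $n\ge0$. In particular the germ is strongly regular.
\end{lemma}

\begin{proof}
In suitable coordinates $F=z^3/3-\epsilon(\tau)z+\frac12\sum y_i^2$, up to a function of $\tau$. Integrating out the $y_i$ reduces us to $N=1$, with frame $dz,z\,dz$. For $\omega=dz$, the graph sum is the formula of \cite{PPZ15} for the shifted $3$-spin class, up to rescaling. It is a Laurent polynomial in $\epsilon$ whose polar coefficients are Pixton's relations. These vanish in Chow by \cite{Jan17}.

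In general $\omega\equiv(a(u)+b(u)z)\,dz$ with $a$ a unit, and we may assume $a=1$ by Lemma~\ref{l:formal}(4). Treat $\epsilon$ and the coefficients $b_j$ of $b$ as independent variables. After multiplication by a power of $1-b_0^2\epsilon$, the graph sum is a polynomial in the $b_j$ and $\epsilon^{\pm1/2}$. By Lemma~\ref{l:formal}(3), its Taylor coefficients in the $b_j$ are polynomials in $\epsilon$. So it is a polynomial in the $b_j$ and $\epsilon$.
\end{proof}

\subsection{A critical point crosses a pole}
We add a logarithmic term to the function, which moves this degeneration into codimension two. Fix $r\geq2$, $k\le-1$ and a unit $G(z,\tau,u)$ near $z=0$. For small $\epsilon,t$ consider
\begin{equation}\label{eq:log}
X=\frac{z^r}r-\epsilon z-t\log z,\qquad\omega=G\,z^{k-1}dz,\qquad\phi_a=z^{a-1}dz\quad(0\le a\le r-1).
\end{equation}
For $\epsilon=0$ this is the spectral curve of Chiodo's classes \cite{LPSZ17}. For $k=-1$ and constant $G$, the limit $t\to0$ below is a version of the graphwise limit theorem of \cite{GJ26}.

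When $\epsilon=0$ the critical points satisfy $p^r=t$, and the integrals are Gamma functions. For every $r\ge1$ and every integer $b$, Stirling's series gives
\begin{equation}\label{eq:stirling}
\br{z^{b-1}dz}_p=\frac{p^b}{\sqrt{rt}}\,\beta_{b/r}\Bigl(\frac{ru}t\Bigr),\qquad
\beta_\lambda(u)=\exp\sum_{j\ge1}\frac{(-1)^{j-1}B_{j+1}(\lambda)}{j(j+1)}u^j,
\end{equation}
where the $B_j$ are the Bernoulli polynomials.

\begin{proposition}\label{p:log}
For $t\neq0$, the $\phi_a$ form a frame with $\eta_{ab}=\delta_{a+b,r}+\delta_{a,0}\delta_{b,0}/t$. Consider the graph sums of \eqref{eq:log} with $n\ge1$ legs taken from $\phi_1,\dots,\phi_{r-1}$, and possibly one more leg $\varphi\omega$. They are holomorphic near $\epsilon=t=0$. On $t=0$ they equal the graph sums of $(z^r/r-\epsilon z,\omega)$ in the frame $\phi_1,\dots,\phi_{r-1}$. In particular, this last pair is strongly regular.
\end{proposition}

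\begin{proof}
The critical points are the roots of $z^r-\epsilon z-t$. For $t\neq0$ they are non-zero and at most double. Near a parameter with $t=0$ and $\epsilon\ne0$ they are simple, and exactly one of them, denoted by $\star$, tends to $0$. We first work near such a parameter.

\emph{Step 1: the small critical point.} Near $z=0$ there is a coordinate $\zeta=ze^{\gamma(z)}$, holomorphic in the parameters, with $X=\zeta-t\log\zeta+t\gamma(0)$. Indeed, the equation for $\gamma$ is
\[
e^{\gamma}-t\,\frac{\gamma-\gamma(0)}z=\frac{z^{r-1}}r-\epsilon .
\]
It is solvable at $t=0$, and the implicit function theorem applies in the Banach space of bounded holomorphic functions on a small disc.

Put $\theta_b=\zeta^{b-1}d\zeta$. Integration by parts gives $(\zeta-t)\varphi\,\theta_b\equiv u(b\varphi+\zeta\varphi')\theta_b$. By repeated division by $\zeta-t$, every holomorphic multiple of $\theta_b$ is equivalent to $c(u)\theta_b$ with $c$ holomorphic. Moreover $\theta_1\equiv t\theta_0$. We take $e_\star=\theta_0$ as local frame. By \eqref{eq:stirling} with $r=1$, its pairing is $1/t$. Since $\phi_0-\theta_0$ and $\phi_1,\dots,\phi_{r-1}$ are holomorphic at $\zeta=0$, we obtain
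\begin{equation}\label{eq:M}
M_a^\star=\delta_{a,0}+O(t),\qquad\omega\equiv c(u)\theta_k,\qquad\varphi\omega\equiv c'(u)\,\omega,
\end{equation}
where $c$ is a unit and $c'$ is holomorphic.

\emph{Step 2: the pairing.} By \eqref{eq:M}, the series $(\phi_a,\phi_b)-\delta_{a,0}\delta_{b,0}/t$ is holomorphic outside $\epsilon=t=0$, and hence everywhere. Give $z,\epsilon,t,u$ the weights $1,r-1,r,r$. The series has weight $a+b-r\le r-2$, so it is constant, and it vanishes unless $a+b=r$. In that case it equals $1$ by \eqref{eq:stirling}. For $a,b\geq1$ the contribution of $\star$ is $O(t)$, so $\phi_1,\dots,\phi_{r-1}$ is a frame at $t=0$.

\emph{Step 3: orders in $t$.} By \eqref{eq:stirling}, the degree $d$ part of the local graph sum for the form $\theta_k$, with $n$ legs $e_\star$, is a constant class times $t$ to the power
\begin{equation}\label{eq:order}
\bigl(\tfrac12-k\bigr)(2g-2+n)-\tfrac n2-d\ \geq\ 3g-3+n-d .
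\end{equation}
So it is holomorphic for dimension reasons. By Lemma~\ref{l:formal}(4), the same is true for $\omega$. By \eqref{eq:M} and Lemma~\ref{l:formal}(1), it remains true with an extra leg $\varphi\omega$. The only exception is $\Omega^{\rm loc}_{0,3}(e_\star,e_\star,\varphi\omega)=c'(0)/t$.

We have $\eta^{00}=\eta_{\rm loc}^{\star\star}=t$. Therefore \eqref{eq:Q} and \eqref{eq:M} show that $Q$ is holomorphic, that $Q^{\star b}=O(t)$ for $b\ne\star$, and that $Q^{\star\star}=O(t^2)$. In the expansion of Lemma~\ref{l:local}, every half-edge and every holomorphic leg at a vertex of colour $\star$ thus brings a factor $t$. Each such vertex has at least one of them, and the exceptional vertex has two. So all terms are holomorphic, and those involving $\star$ vanish at $t=0$. At $t=0$ the remaining terms form the graph sum of $z^r/r-\epsilon z$, because $\eta^{00}$ vanishes there.

\emph{Step 4: extension.} For $t\ne0$ the graph sums are holomorphic by Lemmata~\ref{l:local} and~\ref{l:A2}. So they are holomorphic outside $\epsilon=t=0$, and Hartogs' theorem concludes the proof.
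\end{proof}

\subsection{The general case}
\begin{theorem}\label{t:reg}
Let $F$ be a family and $\omega=G\,dx/\prod_jH_j^{l_j}$, where $G$ is a unit, the $H_j$ are holomorphic functions and $l_j\geq2$. Assume that no critical point of the general $F_\tau$ is a zero of some $H_j$. Then $(F,\omega)$ is strongly regular.
\end{theorem}

\begin{proof}
By Lemma~\ref{l:local} we may work near one critical point. Enlarge the base by adding to $F$ a general polynomial of degree at most three without constant term, and to each $H_j$ a general affine function. The original graph sums are restrictions of the new ones.

The new critical locus is smooth. A system of coordinates on it is given by $x$, $\tau$, the second and third derivatives of $F$, and the values and gradients of the $H_j$. So, outside a closed analytic subset of codimension two, each of its points is of one of three kinds:
\begin{itemize}
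\item a Morse point where no $H_j$ vanishes;
\item an $A_2$ point where no $H_j$ vanishes;
\item a Morse point where exactly one $H_j$ vanishes, $dH_j\neq0$, and $F|_{H_j=0}$ is also Morse.
\end{itemize}
The critical locus is finite over the base, so the image of that subset has codimension two. By Hartogs' theorem and Lemma~\ref{l:local}, it is enough to treat these three germs. The first two have been treated.

For the third, take $z=H_j$ as a coordinate. The Morse lemma with parameters gives $F=F_1(z,\tau)+\frac12\sum y_i^2$ with $F_1''\neq0$. A change of $z$ that fixes $z=0$ turns $F_1$ into $z^2/2-\epsilon(\tau)z$, up to a function of $\tau$. After integrating out the $y_i$, the form $\omega$ becomes a unit times $z^{-l_j}dz$, and $\varphi\omega$ becomes a holomorphic multiple of it. This is Proposition~\ref{p:log} with $r=2$ and $k=1-l_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
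Theorem~\ref{t:reg} shows that (3) implies (1), and (1) clearly implies (2). The CohFT axioms pass to the limit. Two Morsifications $F',F''$ are both restrictions of $F'+F''-f$, so the independence statement follows from Lemma~\ref{l:local}.

Assume (2), and suppose that $\omega$ has a zero or a simple pole along a component $Y$ of its divisor. Deform $f$ by all polynomials of degree at most two. Choose a general point $p\in Y$ close to $0$, and a small $\tau_0$ for which $p$ is a non-degenerate critical point of both $F$ and $F|_Y$. By Lemma~\ref{l:local}, we have $\Omega_{0,3}=\Omega^{\rm loc}_{0,3}$, and $\Omega_{1,1}-\Omega^{\rm loc}_{1,1}$ is a holomorphic combination of values of $\Omega^{\rm loc}_{0,3}$. So both local classes are holomorphic at $\tau_0$. If $\br\omega_p=v_0+v_1u+\cdots$ and $\br e_p=1$, then
\[
\Omega^{\rm loc}_{0,3}(e,e,e)=\frac1{v_0},\qquad\int_{\Mbar_{1,1}}\Omega^{\rm loc}_{1,1}(e)=-\frac{v_1}{24v_0^2}.
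\]
If $\omega$ vanishes on $Y$, the first expression has a pole. If $\omega$ has a simple pole, use the normal form $z^2/2-\epsilon z$ from the previous proof. Then $\epsilon v_0$ and $\epsilon^3v_1$ are units, so the second expression has a pole. Both cases are contradictions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
The gradient map of $f$ is finite, so $F$ is a Morsification. Put $\wt u=1$ and $\wt\tau_i=1-\wt x_i>0$. Then $\br\alpha_p$ has weight $\wt\alpha-N/2$ and $E_{pq}$ has weight $-1$. Hence $[\Omega_{g,n}(\boldsymbol\phi)]_d$ is homogeneous of weight $D-d$ in $\tau$. It is holomorphic, so it is zero for $d>D$, is constant for $d=D$, and vanishes at $\tau=0$ for $d<D$.

By \eqref{eq:parts} we have $u\omega\equiv\nu-\sum_i\tau_i(\xi x_i)\omega$. Insert this in Lemma~\ref{l:formal}(2). By strong regularity, the terms with a factor $\tau_i$ vanish at $\tau=0$. What remains is the modified unit axiom.
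\end{proof}

\begin{remark}
Besides the formal calculus of tautological classes, these proofs use only Pixton's relations and the vanishing of classes above the dimension.
\end{remark}

\subsection{Simple poles along the zero fibre}
A simple pole is harmless for the following special deformations in two variables.

\begin{lemma}\label{l:simple}
Let $F=x\,G(x,y,\tau)$ be a germ of a family at a point of $x=0$, and let $\omega=dx\,dy/x$. Then $(F,\omega)$ is regular, the critical points on $x=0$ being omitted.
\end{lemma}

\begin{proof}
Consider the larger family $x(G-\lambda)-\sigma y$. For $\sigma\ne0$ it has no critical point on $x=0$. For $\sigma=0$, its critical points on $x=0$ are the zeros of $G(0,y,\tau)-\lambda$. Outside a subset of codimension two in the base these zeros are simple, and then the points are Morse with $G_y\ne0$. Equation \eqref{eq:parts} for $\xi=\de_y$ gives $\sigma\omega\equiv G_y\,dx\,dy$. So the vertex factor of such a point is $\sigma^{2g-2+n}$ times a holomorphic class.

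All other germs are regular by Theorem~\ref{t:reg}. By Lemma~\ref{l:local} and Hartogs' theorem, the larger family is regular. On $\sigma=\lambda=0$, the colours lying on $x=0$ drop out.
\end{proof}

\section{Comparison with spin curves}\label{s:spin}

\subsection{Chiodo's formula}
A \emph{weighting} of $\Gamma$ assigns $b(e)\in\{0,\dots,r-1\}$ to each half-edge and $a_i$ to the $i$-th leg. Modulo $r$, the weights must add up to $0$ on each edge and to $k(2g(v)-2+n(v))$ at each vertex. Put
\[
C_{\Gamma,b}=\frac{1}{|\Aut\Gamma|}\iota_{\Gamma*}\Bigl[\prod_v\V(\beta_{k/r})\prod_i\beta_{a_i/r}(\psi_i)\prod_{\{e,e'\}}\frac{1-\beta_{b(e)/r}(\psi_e)\beta_{b(e')/r}(\psi_{e'})}{\psi_e+\psi_{e'}}\Bigr].
\]
Chiodo's formula \cite{Chi08}, in the form of \cite[proposition 4 and corollary 4]{JPPZ17}, states that
\begin{equation}\label{eq:chiodo}
\rho_*c(\mathcal V)=\sum_{\Gamma,b}r^{2g-1-h^1(\Gamma)}C_{\Gamma,b}.
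\end{equation}
It is the push-forward of a formula on the space of roots. There, the term $(\Gamma,b)$ is carried by the stratum of roots with dual graph $\Gamma$ and weights $b$, and its decoration is pulled back from the moduli space of curves.

\subsection{Type $A$}
\begin{proof}[Proof of Theorem~\ref{C}(1) and (3)]
Part (3) is Lemma~\ref{l:formal}(5). For (1), Proposition~\ref{p:log} allows us to compute the limit along $\epsilon=0$. Insert \eqref{eq:stirling} in \eqref{eq:graph}, and write $\delta_{pq}=\sum\eta^{bb'}p^bq^{b'}/(rt)$. This assigns weights $b,b'$ to the two halves of each edge. A vertex of colour $p$ then carries the scalar
\[
(rt)^{g(v)-1}p^{\sum b-k(2g(v)-2+n(v))}.
\]
The sum over $p$ imposes the vertex condition and gives a factor $r$. Since $\eta^{bb'}t^{(b+b')/r}=t$ on every edge, we obtain
\begin{equation}\label{eq:eps0}
\Omega_{g,n}(\boldsymbol\phi)\big|_{\epsilon=0}=\sum_dr^dt^{D-d}\sum_{\Gamma,b}r^{g-h^1(\Gamma)}[C_{\Gamma,b}]_d=r^{1-g}\sum_dr^dt^{D-d}\rho_*c_d(\mathcal V)
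\end{equation}
for the form $z^{k-1}dz$. Passing to $d(z^k)$ multiplies this by $k^{2-2g-n}$. Setting $t=0$ gives the formula for $\Theta^{r,s}$.

For $n=0$, the proof of Proposition~\ref{p:log} still shows that the graph sum of \eqref{eq:log} is holomorphic. Its restriction to $t=0$ is now $\Omega_{g,0}$ plus the local class of $\star$ on $\Mbar_g$. By \eqref{eq:order}, this extra class vanishes unless $k=-1$ and $d=3g-3$.

Let $k=-1$. At $t=0$ we have $\zeta=-\epsilon z+\cdots$, so $c(0)=\epsilon$ in \eqref{eq:M}. By \eqref{eq:eps0} with $r=1$, the extra class is $\epsilon^{2-2g}$ times the Euler class of the bundle with fibre $H^1(C,\mathcal K^{-1})$. This is the logarithmic tangent bundle of $\Mbar_g$, whose Euler number is $\chi(\mathcal M_g)$; compare \cite{GLN23}. By homogeneity, the sum of $\Omega_{g,0}$ and the extra class vanishes in degrees above $D$. As $D=(r+2)(g-1)/r<3g-3$, the result follows.
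\end{proof}

\subsection{Type $D$}
\begin{proof}[Proof of Theorem~\ref{C}(2)]
The substitution $x=z^2$, $y=y'/z+\tau/z^2$ gives $F=z^r/r-\tau^2/(2z^2)+y'^2/2$. After integrating out $y'$, the forms $\phi_a,\phi_*,\omega$ become $z^{a-1}dz$, $\tau z^{-2}dz$ and $d(z^k)$. We use these forms for the larger family
\[
X=\frac{z^r}r-\frac{\tau^2}{2z^2}-t\log z,
\]
keeping one critical point from each pair $\pm p$. The critical points satisfy $x^{m+1}-tx+\tau^2=0$. For $\tau\neq0$ they are non-zero and at most double.

Near a parameter with $\tau=0$ and $t\neq0$, the critical points are simple and one of them tends to zero. In the coordinate $\zeta=z/\tau$, this one is an ordinary Morse point of $\tau^r\zeta^r/r-1/(2\zeta^2)-t\log\zeta$, with $\zeta^2$ close to $1/t$. There the forms $\phi_a=\tau^a\zeta^{a-1}d\zeta$ and $\phi_*=\zeta^{-2}d\zeta$ are holomorphic, and $\omega=\tau^kd(\zeta^k)$. So its vertex factor is holomorphic and vanishes at $\tau=0$.

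The pairings of our forms are therefore holomorphic outside $\tau=t=0$, and hence everywhere. Give $z,\tau,t,u$ the weights $1,m+1,r,r$. The pairing $(\phi_a,\phi_b)$ is even in $\tau$ and has weight $a+b-r<r$, while $(\phi_a,\phi_*)$ is odd in $\tau$ and has weight $a-m<m+1$, and $(\phi_*,\phi_*)$ has weight zero. So they are constant. Evaluating at $\tau=0$ gives
\[
(\phi_a,\phi_b)=\tfrac12\delta_{a+b,r},\qquad(\phi_a,\phi_*)=0,\qquad(\phi_*,\phi_*)=-\tfrac12 .
\]
Thus we have a frame. By Lemmata~\ref{l:local} and~\ref{l:A2} and Hartogs' theorem, the graph sum is holomorphic in $(\tau,t)$. We compute its limit along $\tau=0$.

On $\tau=0$ the small point drops out, and the brackets of $\phi_*$ vanish at the other points. What remains is the graph sum of the $m$ points $p^r=t$, taken up to sign, in the frame $(\phi_a)$. In this theory $\phi_s\equiv(u+t/k)\omega$, so Lemma~\ref{l:formal}(1) gives the modified unit axiom in the limit. The computation of \eqref{eq:eps0} applies with three changes: only odd weights occur, each edge gains a factor $2$, and each vertex gains a factor $\frac12$. The limit is therefore
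\begin{equation}\label{eq:odd}
r^Dk^{2-2g-n}\sum_{\Gamma,\ b\text{ odd}}2^{h^1(\Gamma)-1}r^{g-h^1(\Gamma)}[C_{\Gamma,b}]_D .
\end{equation}

It remains to insert $\operatorname{sgn}$ in \eqref{eq:chiodo}, as was done for $k=1$ in \cite[section 9]{GKL21}. This multiplies the term $(\Gamma,b)$ by the mean of $\operatorname{sgn}$ over the roots with weights $b$ on a curve with dual graph $\Gamma$. We use the description of parity on nodal curves from \cite{Cor89}.

Suppose that an edge has even weights. Then it is non-separating, because $k$ and the $a_i$ are odd. Multiplying the gluing of $L$ at this node by a primitive $r$-th root of unity changes the gluing of the theta characteristic by $-1$, and this reverses the parity. So the mean is zero.

If all weights are odd, the parity is the sum of the parities of the theta characteristics induced on the normalised components. These are equidistributed, so the mean is $\prod_v2^{-g(v)}=2^{h^1(\Gamma)-g}$. Comparison with \eqref{eq:odd} gives the stated formula.
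\end{proof}

For $(g,n)=(1,1)$ there are only two graphs. We use $B_2(\lambda+1)-B_2(\lambda)=2\lambda$, together with $\sum_bB_2(b/r)=\frac1{6r}$ and $\sum_{b\text{ odd}}B_2(b/r)=-\frac1{12m}$. The formulas above then give
\begin{equation}\label{eq:11}
\int_{\Mbar_{1,1}}\Theta_{1,1}(\phi_s)=\frac{rk-1}{24k}\ \text{ in type } A_{r-1},\qquad
\int_{\Mbar_{1,1}}\Theta_{1,1}(\phi_s)=\frac{mk+1}{24k}\ \text{ in type } D_{m+1}.
\end{equation}
Both numbers are non-zero.

\section{Integrability}\label{s:int}

\subsection{Drinfeld--Sokolov hierarchies}
Let $f$ be simple of type $\mathfrak g$. The base of its homogeneous miniversal deformation $F$ is a Frobenius manifold, with primitive form $dx$, product $\bullet$ and flat coordinates $\tau^a$ \cite{Sai83}. With $\varphi_a=\de F/\de\tau^a$, the forms $\phi_a=\varphi_adx$ are a frame, $\phi_1=dx$, and
\begin{equation}\label{eq:prim}
\bigl(\varphi_a\varphi_b-u\,\de_{\tau^a}\varphi_b\bigr)\,dx\equiv\phi_a\bullet\phi_b .
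\end{equation}
We have $\wt\phi_a=m_a/h+(N-1)/2$. These weights differ by less than $1$, so at $\tau=0$ any two homogeneous frames are related by a constant matrix.

The descendant potential of a CohFT $\Theta$ on the span of the $\phi_a$ is $e^{\cF/\hbar}$, where
\[
\cF=\sum_{g\geq0,\,n\geq1}\frac{\hbar^g}{n!}\int_{\Mbar_{g,n}}\Theta_{g,n}(\mathbf t,\dots,\mathbf t),\qquad\mathbf t=\sum_{a,j}t_{a,j}u^j\phi_a .
\]
The sum is over stable $(g,n)$, and $u$ acts in the $i$-th argument as $\psi_i$. Put $T=t_{1,0}$ and $w_a=\de_T\de_{t_{a,0}}\cF$. The potential is a \emph{tau function of type $\mathfrak g$} if
\begin{equation}\label{eq:DS}
\de_{t_I}\de_{t_J}\cF=P_{IJ}(w,\de_Tw,\de_T^2w,\dots;\hbar)\qquad\text{for all indices } I,J.
\end{equation}
Here the polynomials $P_{IJ}$ are the two-point functions of the Drinfeld--Sokolov hierarchy in normal coordinates, with times normalised as in the ADE Witten conjecture \cite{LRZ15,BDY21}. At $\hbar=0$ the hierarchy becomes the principal hierarchy of the Frobenius manifold. In particular, the point with flat coordinates $\tau^a=\sum_b\eta^{ab}w_b|_{\hbar=0}$ satisfies
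\begin{equation}\label{eq:principal}
\de_{t_{a,0}}\tau=\phi_a\bullet\de_T\tau .
\end{equation}

We use the positive ADE Witten conjecture in the following form. It is due to \cite{GM05,FGM10}; see \cite{LRZ15} for the passage from Hirota equations to \eqref{eq:DS}. Let $\cF_\tau$ be the potential of the graph sum for $\omega=dx$.

\begin{theorem}\label{t:ADE}
If $F_\tau$ is Morse, then the series $\frac12W_\tau(\mathbf t,\mathbf t)+\cF_\tau([S_\tau\mathbf t]_+)$ solves \eqref{eq:DS}.
\end{theorem}

Up to affine terms, this series is the expansion at $\tau$ of the logarithm of Givental's total descendant potential, multiplied by $\hbar$ \cite{Giv01}. The matrix $S_\tau=1+O(u^{-1})$ is the calibration, $W_\tau$ is the genus zero two-point form, and $[\,\cdot\,]_+$ discards negative powers of $u$. The coefficients of $S_\tau$ and $W_\tau$ are polynomials in $\tau$, with $S_0=1$ and $W_0=0$.

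\subsection{The negative ADE Witten conjecture}
\begin{proof}[Proof of Theorem~\ref{D}]
By Theorem~\ref{t:ADE}, $\cF_\tau$ satisfies a system $\mathrm{DS}_\tau$ of polynomial equations in its derivatives of order at least two. The coefficients are independent of $\mathbf t$ and polynomial in $\tau$, and $\mathrm{DS}_0$ is \eqref{eq:DS}. Each Taylor coefficient of $\mathrm{DS}_\tau$ in $\mathbf t$ and $\hbar$ is a polynomial relation among finitely many descendant integrals.

Fix a Morse parameter $\tau$, and regard the series $v_p=\br\omega_p$ in \eqref{eq:graph} as free data. Each descendant integral is a polynomial in the $v_p(0)^{-1}$ and in finitely many coefficients of the $v_p$. The matrix $\br{\phi_a}_p$ is invertible, so every formal variation of the data $v_p=\br{dx}_p$ comes from a form $dx+\delta$. By Lemma~\ref{l:formal}(3), the corresponding potential is $\cF_\tau(\mathbf t-u\delta)$ up to a constant, and this still solves $\mathrm{DS}_\tau$.

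Our relations are thus rational identities in the $v_p$ that hold on a formal neighbourhood of one point. So they hold whenever all $v_p(0)\ne0$. They also hold when some points are omitted, since omitting $p$ is the limit of replacing $v_p$ by $\lambda v_p$ as $\lambda\to\infty$.

Any deformation of $f$ is induced from the miniversal one by a change of coordinates that is the identity on the central fibre. By Lemma~\ref{l:local} we may use the induced frame. For general parameters, the potential of the graph sum then solves $\mathrm{DS}_\tau$. If the graph sum is holomorphic at the origin, its value there solves $\mathrm{DS}_0$ by continuity.
\end{proof}

\subsection{Existence in the whole range}
\begin{proof}[Proof of Theorem~\ref{E}, existence]
For each entry of the table we need a regular homogeneous deformation, a modified unit, and one non-zero descendant integral. Purity then follows as in Theorem~\ref{B}, and integrability follows from Theorem~\ref{D}. Each modified unit below has the weight of a form $\phi_a$ with $m_a=s$, so it is equivalent to a constant combination of the frame.

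Types $A$ and $D$ are covered by Theorems~\ref{B} and~\ref{C} and by \eqref{eq:11}, with $\xi=z\de_z/k$ in type $A$.

The entries for $E_6$ and $E_8$, and the entry $s=1$ for $E_7$, are products of a type $A$ class with a class $\Theta^{f',dx}$. The vector field of the type $A$ factor gives the modified unit. The class $\Theta^{f',dx}_{1,1}(dx)$ has degree zero and equals the Milnor number of $f'$. So \eqref{eq:11} again gives a non-zero integral.

For the other $E_7$ entries we drop $z$ and take $f=x^3+xy^3$. If $H=x$ or $x^2$, a multiple of $3x\de_x-y\de_y$ satisfies the conditions on $\xi$ in Theorem~\ref{B}. If $H=y^2$ or $xy^2$, so does $-y\de_y$. For $H=x^2$ and $H=y^2$, Theorem~\ref{B} applies directly. For $H=x$ and $H=xy^2$ we use
\[
F=x\,(x^2+y^3+\tau_1y+\tau_0).
\]
The general member has four Morse points with $xy\neq0$, and three omitted Morse points on $x=0$. For $(\tau_0,\tau_1)\neq0$ the germs are as follows.
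\begin{itemize}
\item At a point with $x\ne0$, the germ is strongly regular by Theorem~\ref{t:reg}.
\item At a point with $x=0$ and $y\neq0$, it is regular by Lemma~\ref{l:simple}. When $H=xy^2$ we use $-1/y$ as the second coordinate.
\item The origin is critical only if $\tau_0=0$. It is then a Morse point, which stays on $x=0$ and is omitted.
\end{itemize}
By Lemma~\ref{l:local} and Hartogs' theorem, the graph sum is holomorphic. This remains true with an extra leg $x\varphi\omega$, which is holomorphic at points of the second kind. Since $x$ divides $\xi(F-f)$, the proof of the modified unit axiom in Theorem~\ref{B} applies.

By \eqref{eq:graph}, $\Theta_{0,3}(\phi_1,\phi_1,\phi_a)$ is the residue pairing of $H$ and $\varphi_a$. The classes of $x$, $x^2$ and $y^2$ in the Milnor ring are non-zero, which settles these three cases.

For $H=xy^2$ we compute $\int\Omega_{1,1}(\nu)$, where $\nu=-3xy^3\omega$. It has weight zero, so we may take $\tau_0=0$ and $\tau_1\neq0$. Equation \eqref{eq:parts} for $x\de_x$ and $y\de_y$ gives $\nu\equiv(\frac94F+\frac32u)\omega$. Since $N=2$, we have $\br{F\omega}_p/\br\omega_p=F(p)+u+O(u^2)$. The two graphs of type $(1,1)$ therefore give
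\[
\int_{\Mbar_{1,1}}\Omega_{1,1}(\nu)=\frac{4}{24}\cdot\frac{15}4+\frac98\sum_pF(p)E_{pp}(0,0).
\]
We may include the omitted points in the sum, because $F$ vanishes at them.

Now $E_{pp}(0,0)=(R_1)_{pp}$, where $R$ is the $R$-matrix of the Frobenius manifold. It satisfies $[R_{j+1},U]=(j+\mu)R_j$, where $U=\operatorname{diag}F(p)$ and $\mu$ has eigenvalues $m_a/h-\frac12$ \cite[section 3]{PPZ15}. For distinct critical values this gives $(R_1)_{pp}=-\sum_{q\ne p}\mu_{pq}\mu_{qp}/(F(p)-F(q))$. Hence
\[
\sum_pF(p)(R_1)_{pp}=-\tfrac12\operatorname{tr}\mu^2=-\tfrac7{27},
\]
and by continuity this holds at all Morse parameters. The integral is $\frac58-\frac7{24}=\frac13\neq0$.
\end{proof}

\subsection{Non-existence outside the range}
\begin{proof}[Proof of Theorem~\ref{E}, necessity]
Let $\Theta$ be as in the theorem, and denote its descendant integrals by $\br{\cdots}_{g,n}$. By \eqref{eq:Ds}, an integral with insertions $u^{j_i}\phi_{a_i}$ vanishes unless
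\begin{equation}\label{eq:sel}
\sum_i(m_{a_i}+hj_i)=s(2g-2+n).
\end{equation}
The modified unit axiom gives
\begin{equation}\label{eq:dil}
\br{\cdots,\nu}_{g,n+1}=(2g-2+n)\br{\cdots}_{g,n}.
\end{equation}
By \eqref{eq:sel}, this identity remains true if we replace $\nu$ by its component of exponent $s$, and we do so. Since $\cF\neq0$, this component is non-zero. So $s$ is an exponent.

Restrict the $w_a$ to the $T$-axis. We claim that they are not all constant in $T$. Indeed, by \eqref{eq:DS}, all derivatives of $\cF$ of order at least three lie in the differential ideal generated by the $\de_Tw_a$. If the claim failed, all integrals with $n\geq3$ would vanish, and \eqref{eq:dil} would give $\cF=0$.

The coefficient of $\hbar^gT^j/j!$ in $w_a$ is $\br{\phi_a,\phi_1,\dots,\phi_1}_{g,j+2}$. By \eqref{eq:sel}, it vanishes unless
\begin{equation}\label{eq:init}
m_a+1=2gs+j(s-1).
\end{equation}
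So \eqref{eq:init} must have a solution with $j\ge1$. The numbers $m_a+1$ are
\[
E_6:\ 2,5,6,8,9,12;\qquad E_7:\ 2,6,8,10,12,14,18;\qquad E_8:\ 2,8,12,14,18,20,24,30.
\]
This excludes $s=8,11$ for $E_6$, $s=17$ for $E_7$, and $s=17,23,29$ for $E_8$.

Two cases outside the table remain: $D_{m+1}$ with $s=m$ even, and $E_7$ with $s=9$. In both, the solutions of \eqref{eq:init} with $j\geq1$ have $g=0$. So the genus zero curve $\tau(T)$ is not constant. By \eqref{eq:sel} and \eqref{eq:dil}, the derivative of $\tau$ in the direction $\nu$ equals $T\tau'(T)$ on the $T$-axis. Hence \eqref{eq:principal} gives
\begin{equation}\label{eq:eigen}
\nu\bullet\tau'(T)=T\,\tau'(T),
\end{equation}
where the product is taken at $\tau(T)$.

In the first case, the only solution of \eqref{eq:init} with $j\geq1$ is $j=2$, $m_a=2m-3$. So $\tau(T)$ is a multiple of the vector of exponent $3$. The symmetry $y\mapsto-y$ induces an automorphism of the Frobenius manifold, which fixes this vector and sends $\nu$ to $-\nu$. The two sides of \eqref{eq:eigen} then have opposite parities. So $\tau'=0$, a contradiction.

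In the second case, the only solution with $j\geq1$ is $j=1$, $m_a=7$. So $\tau(T)$ runs along the flat axis of exponent $11$, which corresponds to $xy$. Among the weights $m_a+1$ of the coordinates, only the weight $8$ of this axis is divisible by $8$. The axis is therefore the family $F=f+\sigma xy$. For reasons of weight, the flat fields extending $xy$ and $y^2$ are given along it by $xy$ and $y^2+c\sigma$, for a constant $c$. Since $yF_y\,dx\,dy\equiv u\,dx\,dy$, the left side of \eqref{eq:prim} for these two fields is
\[
\bigl(xy(y^2+c\sigma)-cu\bigr)\,dx\,dy\equiv\bigl(c-\tfrac13\bigr)(\sigma xy-u)\,dx\,dy .
\]
The right side of \eqref{eq:prim} does not involve $u$. So $c=\frac13$, and the product of the two fields is zero. As $\nu$ is a multiple of the second field, \eqref{eq:eigen} gives $\tau'=0$, again a contradiction.
\end{proof}

\begin{remark}
For $s>1$, equation \eqref{eq:init} shows that the initial data are polynomial in $T$ and $\hbar$. The hierarchy and \eqref{eq:dil} then compute all descendant integrals from finitely many. If $2(s-1)>h$, only $g=0$ and $j=1$ can occur, and the initial condition for $\omega=dx/H$ is $\tau(T)=T\cdot[H]$ in the Milnor ring. For $H=1$, this is the initial condition of the positive ADE Witten conjecture.
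\end{remark}

\end{document}
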